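\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}
\usepackage[bookmarks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Mer}{\operatorname{Mer}}
\newcommand{\supp}{\operatorname{supp}}

\title{Marked length spectrum rigidity for endomorphisms of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove marked length spectrum rigidity for holomorphic endomorphisms of $\PP^k$, in every dimension. Suppose that a homeomorphism between Julia sets conjugates two endomorphisms and preserves the absolute values of the Jacobians of the repelling cycles. If one of the maps has empty exceptional set and is not a Latt\`es map, then the homeomorphism extends to a holomorphic or antiholomorphic automorphism of $\PP^k$. For arbitrary endomorphisms we obtain a birational extension, apart from two algebraic obstructions.

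This extends to higher dimension theorems of Sullivan and Ji--Xie. No hyperbolicity of the maps and no regularity of the conjugacy are assumed. The proof uses the full complex Jacobian cocycle to convert the real Liv\v{s}ic relation into algebraic differential equations.
\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Otal \cite{Otal} and Croke \cite{Croke}, a closed negatively curved surface is determined by its marked length spectrum. In Sullivan's dictionary, lengths of closed geodesics correspond to absolute values of multipliers, and a marking corresponds to a conjugacy between Julia sets. Sullivan \cite{Sullivan} proved the resulting rigidity statement for non-linear conformal expanding repellers; see also \cite{PU}. Ji and Xie \cite{JX} proved it for all rational maps other than the Latt\`es, power, and Chebyshev maps.

In higher dimension, multiplier rigidity has been studied mainly through the complex multipliers, viewed as functions on a parameter space. Gauthier--Taflin--Vigny \cite{GTV} showed that they determine a generic endomorphism of $\PP^k$ up to finitely many choices; see also Hutz \cite{Hutz} and Gorbovickis--Taflin \cite{GT}. Cantat--Dujardin \cite{CD} obtained a finiteness theorem for all complex H\'enon maps, which Bianchi--He \cite{BH} applied to a covariance form on hyperbolic components.

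In this paper, we prove the marked length spectrum rigidity theorem for endomorphisms of $\PP^k$. All endomorphisms are holomorphic and have degree at least $2$. The \emph{Julia set} $J_f$ of an endomorphism $f$ is the support of its equilibrium measure $\mu_f$. A \emph{conjugacy} is a homeomorphism $h\colon J_f\to J_g$ with $h\circ f=g\circ h$. We call it \emph{length-preserving} if there is a non-empty relatively open set $\mathcal U\subset J_f$ such that
\begin{equation}\label{eq:length}
|\det Df^n(p)|=|\det Dg^n(h(p))|
\end{equation}
whenever $p\in\mathcal U$, $f^n(p)=p$, and both $p$ and $h(p)$ are repelling. Thus only one real number is prescribed for each cycle, whatever the dimension.

\begin{thm}\label{thm:main}
Let $f$ and $g$ be endomorphisms of $\PP^k$. Assume that $f$ is not a Latt\`es map and has no totally invariant algebraic subset other than $\emptyset$ and $\PP^k$. Then every length-preserving conjugacy $h\colon J_f\to J_g$ is the restriction of a holomorphic or antiholomorphic automorphism of $\PP^k$ conjugating $f$ to $g$.
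\end{thm}

The assumption holds for a generic $f$ of each degree, and nothing is assumed about $g$. Theorem \ref{thm:main} follows from a statement valid for all endomorphisms, including polynomial ones and skew products. To formulate it, let $\K:=\C(\PP^k)$. A \emph{distribution} is a $\K$-vector space of rational vector fields. It is \emph{invariant} if it equals its pull-back by $f$. Given a field $\C\subset\LL\subset\K$, an irreducible hypersurface $D$ is \emph{$\LL$-horizontal} if no element of $\LL^*$ has a zero or a pole along $D$. We write $e_f(D)$ for the ramification index of $f$ along $D$.

\begin{defn}\label{def:special}
The endomorphism $f$ is \emph{split} if it has finitely many non-zero invariant distributions whose intersection is zero.

It is \emph{parabolic over $\LL$} if $\LL\ne\K$ is algebraically closed in $\K$, $f^*\LL\subset\LL$, and there is a function $\nu$ on the set of $\LL$-horizontal hypersurfaces, with values in $\{1,2,\dots,\infty\}$ and equal to $1$ with finitely many exceptions, such that
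$$\nu(f(D))=e_f(D)\,\nu(D).$$
It is \emph{relatively parabolic} if this holds for some $\LL$, and \emph{parabolic} if it holds for $\LL=\C$.
\end{defn}

Geometrically, $\LL$ defines an invariant rational fibration, and $f$ acts as an orbifold covering between its general fibres.

\begin{thm}\label{thm:general}
Let $f$ and $g$ be endomorphisms of $\PP^k$ and let $h\colon J_f\to J_g$ be a length-preserving conjugacy. Assume that $f$ is neither split nor relatively parabolic. Then, after possibly replacing $g$ and $h$ by their complex conjugates, there is a birational map $\tau$ of $\PP^k$ with $\tau\circ f=g\circ\tau$ which agrees with $h$ at every point of $J_f$ where it is defined.
\end{thm}

For $k=1$ no map is split, and the parabolic maps are the Latt\`es, power, and Chebyshev maps \cite{DH}. So Theorem \ref{thm:general} contains the theorem of Ji--Xie. For $k\ge2$, we know of no earlier result of this type, even for expanding maps.

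Two difficulties are specific to higher dimension. First, the derivative is not conformal, and the real-analytic closure of $J_f$ can have several possible dimensions. Second, the theorems of Buff--Epstein \cite{BE} and Inou \cite{Inou}, which extend local holomorphic conjugacies, are one-dimensional. A partial generalization of them is given in \cite{GTV}; Proposition \ref{prop:rational} below applies to every endomorphism.

\subsection{Strategy of the proof}
Like Bianchi--He \cite{BH}, we work with a full complex derivative cocycle, in place of the real geometric potential. Near a repelling point of $f$, the complex Jacobian cocycle gives a holomorphic function $\varphi_\gamma$ for every inverse branch $\gamma$. Condition \eqref{eq:length} implies local identities
$$\varphi_\gamma(z)+\overline{\varphi_\gamma(z)}=\psi(h(z))+\overline{\psi(h(z))},\qquad z\in J_f,$$
with $\psi$ holomorphic. We obtain them from homoclinic orbits, as in \cite{EvS,JX}. The real parts of the $\varphi_\gamma$ are matching functions in the sense of Gogolev--Rodriguez Hertz \cite{GRH}, who used Jacobian data to study expanding maps of closed manifolds; in the conformal case the method goes back to \cite{Sullivan}.

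The complex cocycle splits each identity into four terms, which are holomorphic in $z$, $\bar z$, $h(z)$, and $\overline{h(z)}$ respectively. We regard these as four projections of a single complex manifold. We then eliminate three of the terms, much as one does when bounding the rank of a web; see, e.g., \cite{Henaut}. If $f$ is not split and $h$ is neither holomorphic nor antiholomorphic, this yields differential equations satisfied by all the $\varphi_\gamma$.

A rationality criterion, based on Siu's theorem, shows that these equations can be taken to have rational coefficients. Their solutions have logarithmic singularities along the postcritical set, and a comparison of these singularities shows that $f$ is relatively parabolic. The same criterion extends $h$ once it is known to be locally holomorphic.

\subsection{Examples and consequences}
Both obstructions occur. For polynomials $p,q$ of equal degree, the map $(x,y)\mapsto(x,\bar y)$ is a length-preserving conjugacy between the split maps $(p(x),q(y))$ and $(p(x),\bar q(y))$. It has no holomorphic or antiholomorphic extension for general $p,q$. Flexible Latt\`es maps and their symmetric powers give parabolic counterexamples. We do not claim that rigidity fails for every split or relatively parabolic map. In the plane, the excluded maps can be listed.

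\begin{cor}\label{cor:plane}
The conclusion of Theorem \ref{thm:general} holds for every endomorphism $f$ of $\PP^2$ which is not parabolic and is not projectively conjugate to one of the following:
\begin{enumerate}
\item a product $(p(x),q(y))$ of two polynomials;
\item a suspension $[P(x,y):Q(x,y):z^d]$;
\item a binomial map $[x^d:y^d:R]$ or $[y^d:x^d:R]$, where $R=z^s\prod_i(z^{a+b}+c_ix^ay^b)$.
\end{enumerate}
\end{cor}

For a real function $u$ on $J_f$ with Birkhoff sums $S_nu$, the augmented covariance of \cite{BH} is
$$\operatorname{Cov}^\sharp(u,u):=\Big(\int u\,d\mu_f\Big)^2+\lim_{n\to\infty}\frac1n\int\Big(S_nu-n\int u\,d\mu_f\Big)^2d\mu_f .$$
The second part of the next statement says that it separates marked expanding maps globally. Jacobians are measured there in the Fubini--Study metric.

\begin{cor}\label{cor:smooth}
Let $f$ be as in Theorem \ref{thm:main} and let $h\colon J_f\to J_g$ be a conjugacy. Then $h$ is the restriction of a holomorphic or antiholomorphic automorphism of $\PP^k$ in each of the following cases:
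\begin{enumerate}
\item $h$ extends to a bi-Lipschitz conjugacy between neighbourhoods of the Julia sets;
\item $f$ and $g$ are uniformly expanding on their Julia sets, and $\operatorname{Cov}^\sharp(u,u)=0$ for $u=\log|\Jac f|-\log|\Jac g|\circ h$.
\end{enumerate}
\end{cor}

\subsection{Organization of the paper}
Section \ref{s:prelim} contains preliminaries on inverse branches and distributions. Section \ref{s:rational} establishes the rationality criterion. In Section \ref{s:cocycle} we study the complex Jacobian cocycle. Theorem \ref{thm:general} is proved in Section \ref{s:separation}, and the other statements are deduced from it in Section \ref{s:final}.

\section{Equilibrium measures, conjugacies, and invariant distributions}\label{s:prelim}

Throughout the paper, $f$ is an endomorphism of $\PP^k$ of degree $d$, and we write $J=J_f$ and $\mu=\mu_f$. We denote by $\omega$ the Fubini--Study form, normalized by $\int\omega^k=1$, and by $\Mer(B)$ the field of meromorphic functions on a connected manifold $B$. In an affine chart, $\Jac$ is the complex Jacobian determinant and $dz:=dz_1\wedge\dots\wedge dz_k$.

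\subsection{The equilibrium measure and inverse branches}
We use the following results of Forn\ae ss--Sibony, Briend--Duval \cite{BD99,BD01}, and Dinh--Sibony. They can all be found in \cite[Chapter 1]{DS}.
\begin{enumerate}
\item[(E1)] The measure $\mu$ is mixing, gives no mass to pluripolar sets, and is the unique measure of maximal entropy $k\log d$. We have $f^{-1}(J)=J$.
\item[(E2)] If $F$ is a homogeneous lift of $f$, then $d^{-n}\log\|F^n(z)\|-\log\|z\|$ is bounded on $\C^{k+1}\setminus\{0\}$, uniformly in $n$.
\item[(E3)] The map $f^n$ has at most $(1+o(1))d^{kn}$ fixed points. The counting measure of its repelling fixed points in $J$, divided by $d^{kn}$, converges to $\mu$.
\item[(E4)] For every $\varepsilon>0$ there is a proper algebraic subset $\Sigma_\varepsilon$ with the following property. If $a\notin\Sigma_\varepsilon$, then $d^{-kn}(f^n)^*\delta_a\to\mu$, and there is a ball around $a$ on which every $f^n$ has at least $(1-\varepsilon)d^{kn}$ inverse branches, the diameters of whose images tend to $0$ uniformly as $n\to\infty$.
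\end{enumerate}
By (E1), a holomorphic germ at a point of $J$ which vanishes on $J$ is zero. We set $\Sigma:=\Sigma_{1/4}$ and, for $a\notin\Sigma$, we let $W_a$ be the corresponding ball.

\begin{lem}\label{lem:branch}
If $a\notin\Sigma$ and $O$ is an open set meeting $J$, then some iterate of $f$ has an inverse branch on $W_a$ with image in $O$.
\end{lem}

\begin{proof}
Let $\mu'$ be a limit value of $d^{-kn}\sum\delta_{\gamma(a)}$, the sum being over the branches in (E4). Then $0\ne\mu'\le\mu$, so $\supp\mu'$ contains a point $y$ outside $\Sigma$ and outside the postcritical set. As the preimages of $y$ equidistribute, some inverse branch $\delta$ maps a neighbourhood $N$ of $y$ into $O$. One of the branches $\gamma$ satisfies $\gamma(W_a)\subset N$, and we take $\delta\circ\gamma$.
\end{proof}

\subsection{Conjugacies and regular points}
Let $h\colon J\to J_g$ be a conjugacy. By (E1), $g$ has degree $d$ and $h_*\mu=\mu_g$. We say that $x\in J$ is \emph{$n$-regular} if $x$ is not critical for $f^n$ and $h(x)$ is not critical for $g^n$. Such points form a relatively open subset of $J$ of full measure. If $\delta$ and $\delta'$ are the local inverses of $f^n$ at $x$ and of $g^n$ at $h(x)$, then by continuity of $h$,
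\begin{equation}\label{eq:local-conj}
h\circ\delta=\delta'\circ h\qquad\text{on $J$, near $f^n(x)$.}
\end{equation}
A \emph{regular preimage} of $p$ is a point $x$ such that, for some $n$, $f^n(x)=p$ and $x$ is $n$-regular.

\begin{lem}\label{lem:base}
There is a dense set of periodic points $p\in J\setminus\Sigma$ such that $p$ and $h(p)$ are repelling and the regular preimages of $p$ are dense in $J$.
\end{lem}

\begin{proof}
Apply (E3) to $f$ and $g$. All but $o(d^{kn})$ of the repelling fixed points of $f^n$ in $J$ have a repelling image under $h$, so these points still equidistribute towards $\mu$. Hence every non-empty open subset of $J$ contains such a point $p$ with $p\notin\Sigma$ and $h(p)\notin\Sigma_{1/4}(g)$.

The map $h$ is a bijection from $f^{-n}(p)$ to $g^{-n}(h(p))$. These sets have at most $d^{kn}$ elements, and each has at least $\frac34d^{kn}$ non-critical ones. So $f^{-n}(p)$ has at least $\frac12d^{kn}$ points which are $n$-regular. As in Lemma \ref{lem:branch}, the regular preimages of $p$ therefore accumulate at a point $y\in J\setminus\Sigma$ such that neither $y$ nor $h(y)$ is postcritical. All preimages of $y$ are regular, and so they too are limits of regular preimages of $p$. They are dense in $J$.
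\end{proof}

\subsection{First integrals}
Let $E\neq0$ be an invariant distribution, and set
$$\LL_E:=\{\phi\in\K: Y\phi=0\text{ for all }Y\in E\}.$$
This is a proper subfield of $\K$, algebraically closed in $\K$, and $f^*\LL_E\subset\LL_E$. Any field $\C\subset\LL\subset\K$ with $f^*\LL\subset\LL$ is algebraic over $f^*\LL$, so a valuation is trivial on one of these fields if and only if it is trivial on the other. Hence $D$ is $\LL$-horizontal if and only if $f(D)$ is.

Fix an affine chart and a basis $Y_1,\dots,Y_r$ of $E$ made of polynomial vector fields. The following is the classical argument of Darboux and Jouanolou \cite{Jouanolou}.

\begin{lem}\label{lem:darboux}
Only finitely many $\LL_E$-horizontal hypersurfaces are tangent to all the $Y_j$.
\end{lem}

\begin{proof}
Suppose that there are infinitely many, with irreducible equations $P_i$. The quotients $Y_jP_i/P_i$ are polynomials of bounded degree. Hence the finite sums $\sum c_i\,dP_i/P_i$, $c_i\in\C$, which annihilate $E$ form an infinite-dimensional complex vector space. Choose in it a basis $\alpha_1,\dots,\alpha_t$ of its $\K$-span, and then an element $\alpha$ having a pole along some $\{P_i=0\}$ where all the $\alpha_l$ are regular. Write $\alpha=\sum\phi_l\alpha_l$. As the forms are closed, $\sum d\phi_l\wedge\alpha_l=0$. Contracting with $Y\in E$ gives $\sum(Y\phi_l)\alpha_l=0$, so $\phi_l\in\LL_E$. One of the $\phi_l$ has a pole along $\{P_i=0\}$, a contradiction.
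\end{proof}

\section{Rationality of locally invariant objects}\label{s:rational}

In this section we show that holomorphic objects which are invariant near a piece of the Julia set are rational. We work in an affine chart $\C^k\subset\PP^k$. The letter $C$ denotes constants independent of $n$.

\subsection{A rationality criterion}
The cut-off argument in the next proof is modelled on that of Bedford--Smillie \cite{BS}.

\begin{lem}\label{lem:siu}
Let $U_1,\dots,U_t\subset\C^k$ be disjoint balls, let $U_i'\Subset U_i$, and let $\sigma$ be a holomorphic function on a ball $W$. Suppose that for every large $n$ we are given at least $\frac23d^{kn}$ inverse branches of $f^n$ on $W$, each with image in some $U_i'$. Suppose also that for each index $i$ which occurs there are holomorphic functions $a_{i,n},b_{i,n}$ on $U_i$ such that
\begin{enumerate}
\item $|a_{i,n}|+|b_{i,n}|\le e^{Cd^n}$ on $U_i$, and $\sup_{U_i'}|b_{i,n}|\ge e^{-Cd^n}$;
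\item $a_{i,n}\circ\gamma=\sigma\cdot(b_{i,n}\circ\gamma)$ for each given branch $\gamma$ with image in $U_i'$.
\end{enumerate}
Then $\sigma$ is rational.
\end{lem}

\begin{proof}
Choose smooth functions $0\le\chi_i\le1$, compactly supported in $U_i$ and equal to $1$ on $U_i'$. Consider the meromorphic maps
$$\Phi_{i,n}:=(f^n,a_{i,n}/b_{i,n})\colon U_i\dashrightarrow\PP^k\times\PP^1,$$
and the positive currents of bidimension $(k,k)$ defined by
$$\langle S_n,\theta\rangle:=d^{-kn}\sum_i\int\chi_i\,\Phi_{i,n}^*\theta .$$
The sum is over the indices which occur, and the integrals are computed on resolutions of the graphs.

Let $\omega_n$ be the pull-back by $\Phi_{i,n}$ of the product K\"ahler form. Where $\Phi_{i,n}$ is holomorphic, $\omega_n=(f^n)^*\omega+\beta_n$, where $\beta_n^2=0$ and $\beta_n$ is dominated by a fixed multiple of $dd^c\log(|a_{i,n}|^2+|b_{i,n}|^2)$. By (1), the plurisubharmonic functions $d^{-n}\log(|a_{i,n}|^2+|b_{i,n}|^2)$ are bounded in $L^1_{\rm loc}(U_i)$. So this closed current has mass $O(d^n)$ on compact sets. By (E2), the forms $d^{-n}(f^n)^*\omega$ have uniformly bounded local potentials. The Chern--Levine--Nirenberg inequality \cite[Chapter III]{Demailly} gives
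$$\int_{\supp\chi_i}\omega_n^k=O(d^{kn}),\qquad\int_{\supp\chi_i}\omega\wedge\omega_n^{k-1}=O(d^{(k-1)n}).$$
Thus the $S_n$ have bounded mass. For a smooth form $\theta$ of degree $2k-1$, the Cauchy--Schwarz inequality gives
$$\Big|\int d\chi_i\wedge\Phi_{i,n}^*\theta\Big|\le C\Big(\int_{\supp\chi_i}\omega\wedge\omega_n^{k-1}\Big)^{1/2}\Big(\int_{\supp\chi_i}\omega_n^k\Big)^{1/2}=O(d^{kn-n/2}).$$
Hence any limit value $S$ of $(S_n)$ is a positive closed current. Since $\sum\chi_i\le1$, we have $\langle S,\omega^k\rangle\le1$, where $\omega$ is pulled back from $\PP^k$.

Distinct branches have disjoint images, so (2) shows that $S$ dominates $\frac23$ times the current of integration on the graph of $\sigma$. By Siu's theorem \cite{Siu}, the set where the Lelong number of $S$ is at least $\frac23$ is algebraic. It has an irreducible component $Y$ of dimension $k$ containing this graph, and $S\ge\frac23[Y]$. The degree of the projection $Y\to\PP^k$ is $\int_Y\omega^k\le\frac32$. So this degree is $1$, and $\sigma$ is rational.
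\end{proof}

\subsection{Invariant subspaces and conjugacies}
A \emph{jet cocycle} assigns to each local biholomorphism $\delta$ of $\C^k$ a matrix function $A_\delta$ with values in $\mathrm{GL}_N(\C)$, subject to two conditions. First, $A_{\delta\circ\delta'}=(A_\delta\circ\delta')A_{\delta'}$. Second, the entries of $A_\delta^{\pm1}$ are fixed polynomials in $1/\Jac\delta$ and the partial derivatives of $\delta$ of positive order. The basic example is $A_\delta=D\delta$. Exterior powers of jet cocycles are jet cocycles.

\begin{prop}\label{prop:rational}
Let $B\subset\C^k$ be a ball meeting $J$.
\begin{enumerate}
\item[(a)] Let $A$ be a jet cocycle and $M$ a $\Mer(B)$-subspace of $\Mer(B)^N$. Assume that, for every $n$, we have $A_{f^n}M=M\circ f^n$ near each point of a dense subset of $J\cap B\cap f^{-n}(B)$. Then $M$ is spanned by vectors of rational functions, and $A_fM=M\circ f$.
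\item[(b)] Let $h\colon J\to J_g$ be a conjugacy which agrees on $J\cap B$ with a holomorphic map $\tau\colon B\to\PP^k$. Then $\tau$ is rational, $\tau\circ f=g\circ\tau$, and $\tau=h$ at every point of $J$ where $\tau$ is defined.
\end{enumerate}
\end{prop}

\begin{proof}
In (a), the assumed identity holds near every point of $J\cap B\cap f^{-n}(B)$, by analytic continuation. We may assume that $M\neq0$ and, taking an exterior power, that $M$ is spanned by one holomorphic vector $v$. In (b), let $v$ be a holomorphic lift of $\tau$ to $\C^{k+1}\setminus\{0\}$, and let $G$ be a homogeneous lift of $g$. In both cases, fix a coordinate $v_0\not\equiv0$ of $v$. We show that $\sigma:=v_l/v_0$ is rational for every $l$.

We first spread $v$ over most of $J$. For $\mu$-almost every $x$ there is $m$ such that $f^m(x)\in B\setminus\{v=0\}$ and $x$ is not critical for $f^m$. In case (b) we may also assume that $x$ is $m$-regular. Define a non-vanishing holomorphic vector $v^x$ near $x$ as follows. In case (a), set $v^x:=A_{f^m}^{-1}(v\circ f^m)$. In case (b), let $v^x$ lift $\delta'\circ\tau\circ f^m$, where $\delta'$ is the local inverse of $g^m$ at $h(x)$; near $x$, this map agrees with $h$ on $J$. For $n\ge m$, and near each point of $J\cap f^{-n}(B)$ in a fixed small neighbourhood of $x$, we then have
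\begin{equation}\label{eq:parallel}
[A_{f^n}v^x]=[v\circ f^n]\ \text{ in case (a)},\qquad[G^n(v^x)]=[v\circ f^n]\ \text{ in case (b)}.
\end{equation}
By the Vitali covering theorem for Radon measures, there are finitely many disjoint balls $U_i$, each relatively compact in one of these neighbourhoods, and smaller balls $U_i'\Subset U_i$, with $\mu(\bigcup U_i')>\frac9{10}$. We write $v^i$ for the vector attached to $U_i$.

Choose $a\in(J\cap B)\setminus\Sigma_{1/10}$ with $v_0(a)\ne0$, and a small ball $W$ around $a$. By (E4), for large $n$ at least $\frac23d^{kn}$ inverse branches $\gamma$ of $f^n$ on $W$ have their image in some $U_i'$. Note that $\gamma(a)\in J$. So \eqref{eq:parallel} holds near $\gamma(a)$, hence on $\gamma(W)$.

In case (b), put $w_{i,n}:=G^n(v^i)$. Its norm lies between $e^{-Cd^n}$ and $e^{Cd^n}$, by (E2).

In case (a), write $F^n(1,z)=(F_{n,0}(z),\dots,F_{n,k}(z))$ and $H_n:=F_{n,0}^{k+1}\Jac f^n$. These polynomials, and their derivatives of any fixed order, are bounded by $e^{Cd^n}$ on bounded sets. For a suitable $s$ independent of $n$, the vector
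$$w_{i,n}:=(F_{n,0}H_n)^sA_{f^n}v^i$$
is therefore holomorphic on $U_i$ and bounded by $e^{Cd^n}$. At a point $\gamma(a)$ we have $|F_{n,0}|\ge e^{-Cd^n}$, by (E2) and because $f^n(\gamma(a))=a$. We also have $|\Jac f^n|\ge1/C$ there, by the Cauchy estimates for $\gamma$. It follows that $\|A_{f^n}^{-1}\|\le e^{Cd^n}$ and $\|w_{i,n}\|\ge e^{-Cd^n}$ at $\gamma(a)$.

In both cases $w_{i,n}(\gamma(a))$ is proportional to the fixed vector $v(a)$, so its $0$-th coordinate has modulus at least $e^{-Cd^n}$. Lemma \ref{lem:siu}, applied to the $l$-th and $0$-th coordinates of $w_{i,n}$, shows that $\sigma$ is rational.

By mixing, $J\cap B\cap f^{-n}(B)\ne\emptyset$ for all large $n$. For such $n$ the identity $A_{f^n}M=M\circ f^n$, respectively $\tau\circ f^n=g^n\circ\tau$, holds on an open set, hence everywhere. Comparing $n$ and $n+1$ gives it for $n=1$. Finally, in case (b), the orbit of almost every point of $J\cap B$ is dense in $J$ and avoids the indeterminacy set of $\tau$. Since $\tau=h$ along such an orbit, the last assertion follows.
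\end{proof}

\section{The complex Jacobian cocycle}\label{s:cocycle}

\subsection{Linearizing volume forms}\label{ss:forms}
Let $p\in J\setminus\Sigma$ be a repelling point of period $n_0$, and let $\gamma_0$ be the local inverse of $f^{n_0}$ fixing $p$. Choose affine coordinates in which $\|D\gamma_0(p)\|<1$, and a ball $B\subset W_p$ centred at $p$, so small that $\gamma_0$ is a strict contraction of $B$. With $\lambda:=\Jac\gamma_0(p)$, the convergent product
$$\Omega:=\prod_{j\ge0}\big(\lambda^{-1}(\Jac\gamma_0)\circ\gamma_0^j\big)\,dz$$
is a non-vanishing holomorphic $k$-form on $B$ such that $\gamma_0^*\Omega=\lambda\Omega$. We write $\Jac_\Omega$ for Jacobians computed with respect to $\Omega$.

Let $\mathcal G$ be the semigroup of all inverse branches $\gamma\colon B\to B$ of the iterates $f^n$, $n\ge0$. Choose holomorphic logarithms
$$\ell_\gamma:=\log\frac{\gamma^*\Omega}{dz},\qquad\varphi_\gamma:=\ell_\gamma-\ell_{\rm id}=\log\Jac_\Omega\gamma .$$
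The functions $\varphi_\gamma$ form the \emph{complex Jacobian cocycle} of $f$ on $B$.

\subsection{The Liv\v{s}ic identity}
Let $h$ be a length-preserving conjugacy and let $p\in\mathcal U$ be as in Lemma \ref{lem:base}. Construct $\gamma_0'$, $B'$, $\lambda'$, and $\Omega'$ in the same way for $g$ at $h(p)$. Shrink $B$ so that $h(J\cap B)\subset B'$ and $h\circ\gamma_0=\gamma_0'\circ h$ on $J\cap B$.

\begin{prop}\label{prop:livsic}
For all $n\ge0$ and $x\in J\cap B\cap f^{-n}(B)$, we have
$$|\Jac_\Omega f^n(x)|=|\Jac_{\Omega'}g^n(h(x))|.$$
Consequently, for each $\gamma\in\mathcal G$ there are a point $z_0\in J\cap B$ and a holomorphic germ $\psi$ at $h(z_0)$ such that $\operatorname{Re}\varphi_\gamma=\operatorname{Re}\psi\circ h$ on $J$, near $z_0$.
\end{prop}

\begin{proof}
Assume first that $f^n(x)=p$ and that $x$ is $n$-regular. Let $\delta\colon U\to B$ and $\delta'\colon U'\to B'$ be the corresponding inverse branches, on small balls around $p$ and $h(p)$. We choose the balls so that $h(J\cap U)\subset U'$ and \eqref{eq:local-conj} holds on $J\cap U$. For large $m$, the maps $\gamma_0^m\circ\delta$ and $(\gamma_0')^m\circ\delta'$ are strict contractions of $U$ and $U'$. The fixed point $q_m$ of the first belongs to $J$ and tends to $p$. The fixed point of the second is $h(q_m)$. Both are repelling periodic points, so \eqref{eq:length} gives
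$$|\lambda|^m\,|\Jac_\Omega\delta(q_m)|=|\lambda'|^m\,|\Jac_{\Omega'}\delta'(h(q_m))|.$$
It also gives $|\lambda|=|\lambda'|$. Letting $m\to\infty$ proves the identity at $x$.

Now let $x\in B\cap f^{-n}(B)$ be any regular preimage of $p$. Adding multiples of $n_0$, we find $m\ge n$ such that $f^m(x)=p$ and $x$ is $m$-regular. Apply the first case to $(x,m)$ and to $(f^n(x),m-n)$, and divide. This proves the identity on a dense subset of $J\cap B\cap f^{-n}(B)$, and it extends by continuity.

For the last assertion, let $\gamma$ be a branch of $f^{-n}$. Choose $z_0\in J\cap B$ such that $\gamma(z_0)$ is $n$-regular, and let $\gamma'$ be the local inverse of $g^n$ sending $h(z_0)$ to $h(\gamma(z_0))$. By \eqref{eq:local-conj}, we can take $\psi=\log\Jac_{\Omega'}\gamma'$.
\end{proof}

The neighbourhood of $z_0$ depends on $\gamma$ in an uncontrolled way, since $h$ is only continuous. This will not matter below.

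\subsection{Differential equations and parabolicity}
The next result concerns $f$ alone. A \emph{differential operator with leading term $Y^m$} is an operator of the form $Y^m+R$, where $Y$ is a vector field, $m\ge1$, and $R$ is a linear differential operator of order less than $m$.

\begin{prop}\label{prop:parabolic}
Let $E\ne0$ be an invariant distribution. Assume that, for every non-zero $Y\in E$, there is a differential operator with coefficients in $\Mer(B)$ and leading term a power of $Y$ which annihilates the constants and all the $\varphi_\gamma$, $\gamma\in\mathcal G$. Then $f$ is parabolic over $\LL_E$.
\end{prop}

\begin{proof}
Let $Y_1,\dots,Y_r$ be a polynomial basis of $E$, and let $P_j$ be the operator given for $Y_j$. If $b:=P_j\ell_{\rm id}$ is not zero, replace $P_j$ by $(Y_j-Y_j(b)/b)\circ P_j$. Then $P_j$ annihilates the constants and all the $\ell_\gamma$. Composing with powers of $Y_j$, we may assume that all the $P_j$ have the same order $m$.

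\smallskip
\emph{Step 1: the operators can be taken rational.}
For a holomorphic germ $\ell$ and a local biholomorphism $\delta$, set
$$\mathbf j(\ell):=\big(1,(\partial^\alpha\ell)_{1\le|\alpha|\le m}\big),\qquad\delta^\star\ell:=\ell\circ\delta+\log\Jac\delta .$$
By the chain rule, $A_\delta\,\mathbf j(\delta^\star\ell)=\mathbf j(\ell)\circ\delta$ for a jet cocycle $A$. Let $M$ be the $\Mer(B)$-span of the vectors $\mathbf j(\ell_\gamma)$. Since $\gamma^\star\ell_{\gamma_1}=\ell_{\gamma_1\circ\gamma}$ up to a constant, the pull-back of $M$ by any $\gamma\in\mathcal G$ is contained in $M$. It has the same dimension, so it equals $M$.

Let $x\in J\cap B\cap f^{-n}(B)$ be non-critical for $f^n$, and let $\delta\colon U\to B$ be the corresponding inverse branch on a small ball $U\subset B$ around $f^n(x)$. By Lemma \ref{lem:branch} there is $\gamma\in\mathcal G$ with $\gamma(B)\subset U$. Both $\gamma$ and $\delta\circ\gamma$ preserve $M$. So $\delta$ preserves $M$ on $\gamma(B)$, hence on $U$. By Proposition \ref{prop:rational}(a), $M$ is rational and $f$-invariant.

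An operator $Y_j^m+R$ without term of order zero annihilates all the $\ell_\gamma$ exactly when the linear form given by its coefficients vanishes on $M$. This is a system of affine equations over $\K$ for the coefficients of $R$. It has a solution in $\Mer(B)$, hence in $\K$. From now on the $P_j$ have rational coefficients.

Call a germ $\ell$ \emph{admissible} if $\mathbf j(\ell)$ is a section of $M$. Admissible germs are annihilated by the $P_j$. They are preserved by $\delta^\star$ whenever $\delta$ is a local branch of an iterate of $f$ or of its inverse. In particular, by Lemma \ref{lem:branch}, there is an admissible holomorphic germ at every point of $\C^k\setminus\Sigma$.

\smallskip
\emph{Step 2: comparison of ramification indices.}
Call an $\LL_E$-horizontal hypersurface \emph{good} if it is not contained in $\Sigma$, in the hyperplane at infinity, or in the polar set of some $P_j$, and if some $Y_j$ is not tangent to it. By Lemma \ref{lem:darboux}, all but finitely many horizontal hypersurfaces are good.

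Let $D_1$ and $D_2$ be good, with $f^{n_1}(D_1)=f^{n_2}(D_2)=D$, and let $e_i$ be the ramification index of $f^{n_i}$ along $D_i$. We claim that $e_1=e_2$. Choose a general point of $D$ and preimages $a_i\in D_i$. There are local coordinates $(x,y)\in\C\times\C^{k-1}$ at these three points in which the hypersurfaces are $\{x=0\}$ and $f^{n_i}(x,y)=(x^{e_i},y)$. On a sector in $x$ at $a_2$, the map $\delta(x,y)=(x^{e_2/e_1},y)$ is a branch of $f^{-n_1}\circ f^{n_2}$. Let $\ell$ be an admissible holomorphic germ at $a_1$. Then
$$\delta^\star\ell=\Big(\frac{e_2}{e_1}-1\Big)\log x+u(x^{1/e_1},y)$$
is admissible. Here $u$ is holomorphic at the origin, and includes the contributions of the changes of coordinates.

Some $Y_j$ is transverse to $D_2$ at $a_2$. Up to a unit, $P_j$ is then the sum of $\partial_x^m$ and of terms of lower order in $\partial_x$, with holomorphic coefficients. Therefore, as $x\to0$, the equation $P_j(\delta^\star\ell)=0$ gives
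$$0=(-1)^{m-1}(m-1)!\Big(\frac{e_2}{e_1}-1\Big)x^{-m}+o(|x|^{-m}).$$
This proves the claim.

\smallskip
\emph{Step 3: construction of $\nu$.}
Let $D$ be horizontal. If $D=f^n(D_1)$ for some good $D_1$ and some $n\geq0$, let $\nu(D)$ be the ramification index of $f^n$ along $D_1$. This is well defined by Step 2. Otherwise, set $\nu(D):=\infty$. Then $\nu=1$ on good hypersurfaces, and $\nu(f(D))=e_f(D)\nu(D)$ when $\nu(D)$ is finite.

Suppose that $\nu(D)=\infty$. Then $D$ and the components of its iterated preimages are not good, so they form a finite set $\mathcal P$. Each element of $\mathcal P$ has a preimage in $\mathcal P$, and distinct elements have distinct preimages. So $f$ permutes $\mathcal P$. Hence $f(D)\in\mathcal P$ and $\nu(f(D))=\infty$, as required.
\end{proof}

\section{A separation argument and proof of Theorem \ref{thm:general}}\label{s:separation}

\subsection{Separation of variables}
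Let $Z=B\times T$ be a product of balls, where $T$ may be a point, and let $\pi_1\colon Z\to B$ be the projection. Let $\pi_j$, $j\in I$, be a non-empty finite family of holomorphic submersions defined on $Z$. For a holomorphic vector field $X$ on $Z$ and $y\in T$, let $X^y$ be the vector field $d\pi_1(X)(\cdot,y)$ on $B$. Set
$$E_j:=\operatorname{span}_{\Mer(B)}\{X^y:\ d\pi_j(X)=0,\ y\in T\}.$$
Since $Z$ is Stein, $\ker d\pi_j$ is spanned by global vector fields. Analytic continuation in $y$ then gives a local description of $E_j$:
\begin{equation}\label{eq:Ej}
\parbox{0.86\textwidth}{a germ $\alpha$ of meromorphic $1$-form at $x\in B$ annihilates $E_j$ if and only if $\pi_1^*\alpha$ vanishes on $\ker d\pi_j$ near one, or equivalently every, point of $\pi_1^{-1}(x)$.}
\end{equation}

\begin{lem}\label{lem:separation}
Let $V$ be the set of holomorphic functions $\varphi$ on $B$ such that, on some non-empty open subset of $Z$, we have $\varphi\circ\pi_1=\sum_{j\in I}\psi_j\circ\pi_j$ with $\psi_j$ holomorphic. For every non-zero $Y\in\bigcap_{j\in I}E_j$, there is a differential operator with coefficients in $\Mer(B)$ and leading term a power of $Y$ which annihilates $V$.
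\end{lem}

\begin{proof}
We first work on $Z$, using the standard comparison of good filtrations. Let $\mathcal D$ be the ring of differential operators with coefficients in $\Mer(Z)$, and let $\mathcal D_r$ consist of those of order at most $r$. The graded ring of $\mathcal D$ is a polynomial ring over a field. Let $\mathcal I_j$ be the left ideal of operators which annihilate all local functions of the form $\psi\circ\pi_j$. Take non-zero holomorphic vector fields $X_j$ with $d\pi_j(X_j)=0$, and let $Q$ be their product in some order. It has order $t:=\#I$. We claim that
\begin{equation}\label{eq:Q}
Q^m-R\in\bigcap_{j\in I}\mathcal I_j\qquad\text{for some }m\ge1\text{ and }R\in\mathcal D_{mt-1}.
\end{equation}

Filter the module $\mathcal N:=\bigoplus_j\mathcal D/\mathcal I_j$ by the images $\mathcal N_r$ of $\bigoplus_j\mathcal D_r$, and let $u:=(1,\dots,1)$. By Hilbert's basis theorem, the graded module of $\mathcal Du$ for the induced filtration is finitely generated. Lifting generators, we find $c\ge0$ such that $\mathcal N_r\cap\mathcal Du\subset\mathcal D_{r+c}u$ for all $r$. As $X_j\in\mathcal I_j$, the symbol of $Q$ annihilates the graded module of $\mathcal N$; that is, $Q\mathcal N_r\subset\mathcal N_{r+t-1}$. Thus $Q^mu\in\mathcal D_{m(t-1)+c}u$, and $m=c+1$ gives \eqref{eq:Q}.

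The operator in \eqref{eq:Q} annihilates $\varphi\circ\pi_1$ for each $\varphi\in V$, first on an open set and then on all of $Z$. Fix $y\in T$ outside a proper analytic subset, and restrict to $B\times\{y\}$. We obtain an operator on $B$ of order at most $mt$ which annihilates $V$, and whose symbol in degree $mt$ is $\prod_j(X_j^y)^m$.

Now let $\mathfrak a\subset\Mer(B)[\xi_1,\dots,\xi_k]$ be the graded ideal of symbols of the operators on $B$ which annihilate $V$. We identify vector fields with linear forms in $\xi$. Let $\mathfrak p$ be a prime ideal containing $\mathfrak a$. If $\mathfrak p$ contained none of the $E_j$, we could choose each $X_j$ so that $X_j^y\notin\mathfrak p$ for some $y$, hence for all $y$ outside a proper analytic subset. This would contradict $\prod_j(X_j^y)^m\in\mathfrak a$. So every such $\mathfrak p$ contains some $E_j$, and therefore contains $Y$. Hence a power of $Y$ belongs to $\mathfrak a$, which is the assertion.
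\end{proof}

\subsection{The complexified graph of the conjugacy}
Let $h$ be a length-preserving conjugacy. For a holomorphic object $\phi$, we write $\bar\phi$ for the holomorphic object $z\mapsto\overline{\phi(\bar z)}$. Set
$$\mathbf f:=(f,\bar f,g,\bar g),\qquad\iota(z):=\big(z,\bar z,h(z),\overline{h(z)}\big),\qquad\Gamma:=\iota(J)\subset(\PP^k)^4 .$$
Then $\mathbf f\circ\iota=\iota\circ f$. Let $\pi_1,\dots,\pi_4$ be the projections of $(\PP^k)^4$.

\begin{lem}\label{lem:Z}
There are an open set $O$ with $\emptyset\ne J\cap O\subset\mathcal U$ and a locally closed complex submanifold $Z\supset\iota(J\cap O)$ such that:
\begin{enumerate}
\item for $x\in J\cap O$, a holomorphic germ on $Z$ at $\iota(x)$ which vanishes on $\Gamma$ is zero;
\item the four projections are submersions on $Z$;
\item if $x,f^n(x)\in J\cap O$ and $x$ is $n$-regular, then $\mathbf f^n$ maps the germ of $Z$ at $\iota(x)$ isomorphically onto its germ at $\iota(f^n(x))$.
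\end{enumerate}
\end{lem}

\begin{proof}
Choose a pair $(O,Z)$ with $\dim Z$ minimal. If (1) failed, an open piece of $\Gamma$ would lie in an analytic set of smaller dimension. Passing to iterated singular loci, we could assume that it meets the regular part of that set. This contradicts minimality.

By (1), after shrinking $O$ and $Z$, each $\pi_j$ has constant rank on $Z$. This rank is $k$, since no open piece of a Julia set lies in a submanifold of positive codimension. In (3), $\mathbf f^n$ is a local biholomorphism which identifies the two germs of $\Gamma$. By (1), the germs of $Z$ are their analytic closures.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem \ref{thm:general}]
Choose $p\in O$ as in Lemma \ref{lem:base}, and a ball $B_0$ around $p$ on which the constructions of Section \ref{s:cocycle} apply. Shrink $Z$ around $\iota(p)$ and choose a concentric ball $B\subset B_0\cap O$ so that $Z\simeq B\times T$, with $\pi_1$ the first projection, $\iota(J\cap B)\subset Z$, and $\pi_2(Z)$ contained in the complex conjugate of $B_0$. We define $\mathcal G$ and the $\varphi_\gamma$ using $B$.

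Let $E_2,E_3,E_4$ be the spaces associated with $\pi_2,\pi_3,\pi_4$. The map $\mathbf f$ preserves the fibres of each projection. So \eqref{eq:Ej} and Lemma \ref{lem:Z}(3) show that $f^n$ preserves $E_j$ near every $n$-regular point of $J\cap B\cap f^{-n}(B)$. By Proposition \ref{prop:rational}(a), the $E_j$ are invariant distributions. By Proposition \ref{prop:livsic} and Lemma \ref{lem:Z}(1), for each $\gamma\in\mathcal G$ we have
\begin{equation}\label{eq:four}
\varphi_\gamma\circ\pi_1+\bar\varphi_\gamma\circ\pi_2=\psi\circ\pi_3+\bar\psi\circ\pi_4
\end{equation}
on a neighbourhood in $Z$ of some point of $\iota(J\cap B)$.

Observe that $E_j=0$ means $\ker d\pi_j\subset\ker d\pi_1$. The two kernels have the same rank, so in this case $\pi_j=\tau_j\circ\pi_1$ for a local biholomorphism $\tau_j\colon B\to\PP^k$.

We claim that $E_3=0$ or $E_4=0$. Suppose that both are non-zero. If $E_2\neq0$, set $I:=\{2,3,4\}$. By \eqref{eq:four}, the set $V$ of Lemma \ref{lem:separation} contains all the $\varphi_\gamma$.

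If $E_2=0$, set $I:=\{3,4\}$; we show that the same conclusion holds. We have $\tau_2(z)=\bar z$ on $J\cap B$. Hence $\tau_2\circ\gamma=\bar\gamma\circ\tau_2$ near $J\cap B$, for all $\gamma\in\mathcal G$. The non-vanishing function $b:=\tau_2^*\bar\Omega/\Omega$ on $B$ therefore satisfies $b\circ\gamma_0=(\bar\lambda/\lambda)b$. Evaluating at $p$ gives $\bar\lambda=\lambda$, and iterating $\gamma_0$ shows that $b$ is constant. It follows that $\bar\varphi_\gamma\circ\tau_2-\varphi_\gamma$ is locally constant near $J\cap B$. The left-hand side of \eqref{eq:four} is thus $2\varphi_\gamma\circ\pi_1$ plus a constant, and again $\varphi_\gamma\in V$.

In both cases $V$ also contains the constants, and the invariant distribution $E:=\bigcap_{j\in I}E_j$ is non-zero because $f$ is not split. Lemma \ref{lem:separation} and Proposition \ref{prop:parabolic} show that $f$ is relatively parabolic. This contradiction proves the claim.

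Replacing $g$ and $h$ by their complex conjugates exchanges $\pi_3$ and $\pi_4$, so we may assume that $E_3=0$. Then $h=\tau_3$ on $J\cap B$. Apply Proposition \ref{prop:rational}(b) to $h$ and $\tau_3$, and then to $h^{-1}$ and the local inverse of $\tau_3$ at $p$. We find that $\tau_3$ is birational and has the required properties.
\end{proof}

\section{The excluded maps and proof of Theorem \ref{thm:main}}\label{s:final}

\subsection{Maps with empty exceptional set}
In this subsection, $f$ has no totally invariant algebraic subset other than $\emptyset$ and $\PP^k$. Then every proper algebraic subset $A$ with $f^{-1}(A)\subset A$ is empty, because the decreasing sequence $f^{-n}(A)$ is stationary.

\begin{lem}\label{lem:fibration}
If $\C\subset\LL\subsetneq\K$ is algebraically closed in $\K$ and $f^*\LL\subset\LL$, then $\LL=\C$.
\end{lem}

\begin{proof}
Otherwise $\LL$ defines a rational fibration with irreducible general fibres, of dimension strictly between $0$ and $k$, and $f$ maps general fibres onto fibres. Let $\mathcal Y$ be the closure of the family of general fibres in the Chow variety. The incidence variety $\mathcal X:=\{(z,C)\in\PP^k\times\mathcal Y: z\in|C|\}$ is irreducible, and its projection to $\PP^k$ is birational. Let $A$ be the proper algebraic set of points with infinite fibre. If $A$ were empty, this projection would be an isomorphism by Zariski's main theorem. We would get a surjective morphism $\PP^k\to\mathcal Y$ with $0<\dim\mathcal Y<k$, which is impossible. So $A\ne\emptyset$.

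Let $(f(z),C')\in\mathcal X$. Approximate it by general points of $\mathcal X$, lift their first coordinates to points near $z$ by openness of $f$, and take a limit of the fibres through these points. By continuity of supports, we obtain $(z,C)\in\mathcal X$ with $f(|C|)=|C'|$. Only finitely many cycles of $\mathcal Y$ have a given support. Hence $f(z)\in A$ implies $z\in A$, a contradiction.
\end{proof}

\begin{lem}\label{lem:distribution}
The map $f$ has no invariant distribution of rank strictly between $0$ and $k$. In particular, it is not split.
\end{lem}

\begin{proof}
Such a distribution $E$, of corank $q$, is the kernel of a section $\alpha$ of $\Omega^q_{\PP^k}\otimes\mathcal O(t)$ which vanishes on no hypersurface. Here $t>0$, since $\PP^k$ has no holomorphic $q$-form. Invariance gives $f^*\alpha=R\alpha$, with $R$ homogeneous of degree $(d-1)t>0$. Let $D$ be the image under $f$ of a component of $\{R=0\}$. The pull-back of $\alpha$ to $D$ vanishes, which means that $E$ is tangent to $D$.

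At a general point of a component of $f^{-n}(D)$, write $f^n(x,y)=(x^e,y)$. A frame of $E$ tangent to $\{x=0\}$ pulls back to a frame tangent to $\{x=0\}$. So $E$ is tangent to all the components of all the $f^{-n}(D)$. There are infinitely many of these, as their union is backward invariant. By Lemma \ref{lem:darboux}, $\LL_E\ne\C$. This contradicts Lemma \ref{lem:fibration}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $f$ is relatively parabolic. By Lemma \ref{lem:fibration}, it is parabolic. The $\mathbb Q$-divisor $\Delta:=\sum(1-1/\nu(D))D$ satisfies $f^*\Delta=\Delta+C_f$, where $C_f$ is the critical divisor. In particular $\deg\Delta=k+1$. So for some $m\geq1$ there is a rational $m$-canonical form $\eta$ with divisor $-m\Delta$, and $f^*\eta$ is a constant multiple of $\eta$.

Consider the volume form $|\eta|^{2/m}$. The set of points near which it is not integrable is a proper algebraic set, namely the zero set of the multiplier ideal of $\Delta$. It is backward invariant, hence empty. So $|\eta|^{2/m}$ is a finite measure, and comparing masses gives $f^*|\eta|^{2/m}=d^k|\eta|^{2/m}$. By (E4), it is proportional to $\mu$. By the theorem of Berteloot--Dupont \cite{BeDu}, an endomorphism with absolutely continuous equilibrium measure is a Latt\`es map. This is excluded, so $f$ is not relatively parabolic.

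By Lemma \ref{lem:distribution}, Theorem \ref{thm:general} now applies and gives a birational map $\tau$. Since $\tau\circ f=g\circ\tau$ and $g$ is finite, the union of the hypersurfaces contracted by $\tau$ is backward invariant, hence empty. A birational self-map of $\PP^k$ which contracts no hypersurface is an automorphism.
\end{proof}

\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{cor:plane}]
We use the classification of Favre--Pereira \cite[Theorem C]{FP}. It shows that a foliation invariant under an endomorphism $f$ of $\PP^2$ is a pencil of lines, unless $f$ is conjugate to a binomial map or to the power map composed with a permutation of the coordinates. Maps of the last kind are parabolic. Moreover, if $f$ preserves the pencil of lines through $[0:0:1]$, then $f=[P(x,y):Q(x,y):R(x,y,z)]$.

We may therefore assume that all invariant foliations are pencils of lines. If $f$ is split, it preserves two of them, and so it is a product of polynomials. It remains to treat the case where $f=[P:Q:R]$ is parabolic over $\C(x/y)$. After a linear change of coordinates, $R$ is monic in $z$ and has no term in $z^{d-1}$.

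The horizontal divisor $\Delta:=\sum(1-1/\nu(D))D$ satisfies $f^*\Delta=\Delta+\operatorname{div}(R_z)$. So its degree in $z$ is $1$. As its non-zero coefficients are at least $\frac12$, the divisor $2\Delta$ is defined by a polynomial $H=z^2+bz-4q$, with $b,q\in\C(x,y)$ homogeneous of degrees $1$ and $2$. Comparing monic polynomials in $z$ gives $H(P,Q,R)=H\cdot(R_z/d)^2$. The coefficient of $z^{2d-1}$ shows that $b=0$. Thus
\begin{equation}\label{eq:cheb}
R^2-4q(P,Q)=(z^2-4q)(R_z/d)^2 .
\end{equation}
Differentiating in $z$, we get $d^2R=zR_z+(z^2-4q)R_{zz}$. This equation has a unique monic polynomial solution of degree $d$, characterized by $R(u+q/u)=u^d+(q/u)^d$. Its coefficient of $z^{d-2}$ is $-dq$, so $q$ is a quadratic form. Substituting in \eqref{eq:cheb} gives $q(P,Q)=q^d$.

Up to a linear change of $(x,y)$, there are three cases. If $q=0$, then $R=z^d$ and $f$ is a suspension. If $q=y^2$, then $Q=\pm y^d$ and $f$ is a product in the chart $y=1$. If $q=xy$, then $PQ=x^dy^d$ with $P$ and $Q$ coprime, and $f$ is binomial after rescaling. Theorem \ref{thm:general} applies to all the other maps.
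\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
By Theorem \ref{thm:main}, it is enough to check \eqref{eq:length}.

(1) Let $\gamma$ be the local inverse of $f^n$ at a repelling fixed point $p$. For a small neighbourhood $U$ of $p$, the volume of $\gamma^m(U)$ is comparable to $|\det Df^n(p)|^{-2m}$, by the construction in Section \ref{ss:forms}. The same holds for $g$ at $h(p)$, and a bi-Lipschitz map distorts volumes by a bounded factor.

(2) A conjugacy between expanding repellers is H\"older continuous, so $u$ is H\"older continuous. The measure $\mu$ is the Gibbs state of a constant potential. A H\"older function with zero mean and zero asymptotic variance for such a measure is a coboundary \cite{PU}. Summing $u$ along cycles gives \eqref{eq:length}.
\end{proof}

\end{document}
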